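\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\trace}{\mathrm{Trace}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Natural boundaries for irrational rotations]{Natural boundaries of zeta functions for irrational rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sampling a periodic Bernoulli function along an orbit of an irrational rotation gives a Dirichlet series \(\sum B_r(\{n\alpha+\beta\})n^{-s}\). For \(\beta=0\) these series were studied by Hecke and by Hardy and Littlewood. The latter conjectured in 1923 that they have a natural boundary unless \(\alpha\) is a quadratic irrational. We prove this conjecture. More generally, the series is meromorphic on \(\C\) if \(\alpha\) is quadratic and \(\beta\in\Q(\alpha)\). In every other case it has the natural boundary \(\re(s)=1-r/\gamma\), where \(\gamma\) is the Diophantine type of \(\alpha\). The proof starts from the relation between zeta functions and weighted ergodic averages used by Butler, Emerson and Schulz for Heisenberg cycles. We show that continuation across a single boundary point forces these averages to be asymptotically periodic in the logarithm of time. We also determine the natural boundaries of Beatty zeta functions and of some zeta functions of the harmonic oscillator.
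\end{abstract}
\maketitle

\section{Introduction}

The Dirichlet series \(\sum_{n\ge1}(\{n\alpha\}-\frac12)\,n^{-s}\), where \(\alpha\) is irrational and \(\{x\}\) is the fractional part of \(x\), records how evenly an orbit of a rotation is spread around the circle. Hecke \cite{Hecke} discovered that for quadratic surds it is meromorphic in the whole plane, with poles determined by a unit of \(\Q(\alpha)\); see also \cite{HL2}. Hardy and Littlewood \cite{HL} studied it for arbitrary \(\alpha\), as the first member of the family
\[ \sum_{n\ge1}B_r(\{n\alpha\})\,n^{-s},\qquad r=1,2,\ldots,\]
where \(B_r\) is the \(r\)th Bernoulli polynomial. Let \(p_j/q_j\) be the convergents of \(\alpha\), and let
\begin{equation}\label{eq:type}
\gamma:=\limsup_{j\to\infty}\frac{\log q_{j+1}}{\log q_j}\in[1,\infty]
\end{equation}
be its \emph{type}. They continued the series to the half-plane \(\re(s)>1-r/\gamma\), and proved that the edge of this half-plane is a natural boundary if \(\gamma>1\). They conjectured that it is also a natural boundary if \(\gamma=1\), with the quadratic irrationals as the only exceptions. The case \(\gamma=1\) includes almost every real number, every algebraic irrational (by Roth's theorem), and every number with bounded partial quotients.

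The difficulty is clearest for bounded partial quotients. When \(\gamma>1\), a sparse sequence of rational approximations dominates, and the series behaves like a lacunary one. When the partial quotients are bounded, no scale dominates. The ergodic sums then obey the same bounds whether \(\alpha\) is quadratic or not, and one must detect the failure of periodicity itself.

Our starting point is an idea of Butler, Emerson and Schulz \cite{BES}. They consider \(\trace(fH^{-s})\), where \(H\) is the harmonic oscillator and \(f\) is an observable restricted to an orbit of a flow. They write this zeta function as a Mellin transform of Gaussian time averages of \(f\), so that its continuation becomes a question about the deviation of ergodic averages. For smooth observables and Diophantine linear flows they obtain a continuation to \(\C\) by solving the cohomological equation repeatedly. Knill and Lesieutre \cite{KL} had earlier proved a related result for Dirichlet series with analytic observables.

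In this article we use the same correspondence in the opposite direction, to deduce rigidity of the averages from a continuation of the zeta function. We prove the conjecture of Hardy and Littlewood, and settle the same question for every orbit of the rotation. The series
\begin{equation}\label{eq:Z}
Z_r(s)=Z_r(s;\alpha,\beta):=\sum_{n\ge1}B_r(\{n\alpha+\beta\})\,n^{-s}
\end{equation}
extends meromorphically across some point of the line \(\re(s)=1-r/\gamma\) if and only if
\[ [\Q(\alpha):\Q]=2\quad\text{and}\quad\beta\in\Q(\alpha),\]
and then it extends meromorphically to \(\C\) (Theorem \ref{thm:main}). For example, the imaginary axis is a natural boundary for \(\sum\{n\sqrt[3]{2}\}n^{-s}\), and also for \(\sum\{n\sqrt2+\sqrt3\}n^{-s}\).

For \(\beta=0\), the half-plane of holomorphy, the quadratic case and the case \(\gamma>1\) are the classical results just described. We include them because our argument treats all \(\beta\) together. The main new case is \(\gamma=1\), for which we know of no earlier proof. (The note \cite{Ess} concerns a conjecture of Hardy and Littlewood on Dirichlet series. We have not been able to consult it, and nothing here depends on it.)

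The proof studies the normalized ergodic average \(F(t)\) of length \(e^t\). A regular boundary point of \(Z_r\) produces an interval on which the Fourier transforms of all limits of translates of \(F\) vanish. A nonzero function with such a spectral gap cannot decay exponentially on a half-line. If the partial quotients are unbounded, a rescaled limit does decay in this way. If they are bounded, then \(F\) is an observable along a bounded orbit of the diagonal flow on the space of translated lattices. Outside the quadratic case, the limit set of this orbit contains two orbits which are asymptotic in the past. The difference of the two corresponding limits of \(F\) decays exponentially, and we show that it is nonzero.

Several ingredients have a history. Limits of translates were used to detect natural boundaries by Agmon \cite{Agmon} and by Breuer and Simon \cite{BS}. Our model is their proof of Szeg\H{o}'s theorem on power series with finitely many distinct coefficients, which compares two limits that agree on a half-line. Here we translate in the logarithm of time, and the two limits agree only asymptotically. The link between continued fractions and the diagonal flow is classical (see \cite{Dani}). Our construction of asymptotic orbits adapts a standard argument for expansive systems (see \cite{BW}).

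As an application we find the maximal domain of the Beatty zeta function \(\sum\lfloor n\alpha+\beta\rfloor^{-s}\), whose continuation beyond the imaginary axis was studied for \(\beta=0\) by Sourmelidis \cite{Sou}. We also show that the smoothness hypothesis in the result of \cite{BES} on Kronecker flows cannot be weakened to \(C^k\), for any finite \(k\) and any non-quadratic irrational slope.

Our observables have a single singular point. It would be interesting to treat the indicator function of an interval, where the contributions of the two endpoints can cancel.

\section{Zeta functions and ergodic averages for rotations}

Fix an irrational \(\alpha\) of type \(\gamma\), a real number \(\beta\), and an integer \(r\ge1\). The series \eqref{eq:Z} converges absolutely for \(\re(s)>1\). We put \(1/\infty=0\).

\begin{definition}
The pair \((\alpha,\beta)\) is \emph{quadratic} if \(\alpha\) is a quadratic irrational and \(\beta\in\Q(\alpha)\).

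The line \(\re(s)=\sigma\) is a \emph{natural boundary} for a function meromorphic on \(\re(s)>\sigma\) if the function has no meromorphic continuation to a neighbourhood of any point of the line.
\end{definition}

\begin{theorem}\label{thm:main}
Let \(Z_r(s)=Z_r(s;\alpha,\beta)\).
\begin{itemize}
\item[a)] \(Z_r\) extends holomorphically to \(\re(s)>1-r/\gamma\).
\item[b)] If \((\alpha,\beta)\) is quadratic, then \(Z_r\) extends meromorphically to \(\C\), with at most simple poles.
\item[c)] If \((\alpha,\beta)\) is not quadratic, then \(\re(s)=1-r/\gamma\) is a natural boundary for \(Z_r\).
\end{itemize}
\end{theorem}

The conjecture of Hardy and Littlewood is part c) with \(\beta=0\) and \(\gamma=1\). We give two applications first. Both use the following observation.

\begin{remark}\label{rem:shift}
Let \(c_0,c_1,\ldots\) be meromorphic on \(\C\), with \(c_0\not\equiv0\). Suppose that the functions
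\[ Y(s)-\sum_{0\le l<J}c_l(s)Z_r(s+l)\]
extend meromorphically to right half-planes which exhaust \(\C\) as \(J\to\infty\). By a), the terms with \(l\ge1\) are meromorphic across the line \(\re(s)=1-r/\gamma\). So \(Y\) is meromorphic on \(\C\) in the quadratic case, and otherwise has this line as a natural boundary.
\end{remark}

\begin{corollary}
Let \(\alpha>0\). The Beatty zeta function \(\sum\lfloor n\alpha+\beta\rfloor^{-s}\), summed over the integers \(n\) with \(n\alpha+\beta\ge1\), extends meromorphically to \(\C\) if \((\alpha,\beta)\) is quadratic. Otherwise it has the natural boundary \(\re(s)=-1/\gamma\).
\end{corollary}

\begin{proof}
The number of \(n\) with \(\lfloor n\alpha+\beta\rfloor=m\) is \(1/\alpha+d_{m+1}-d_m\), where \(d_m=B_1(\{(\beta-m)/\alpha\})\). Hence the series equals
\[ \frac{\zeta(s)}{\alpha}-d_1+\sum_{m\ge2}d_m\bigl((m-1)^{-s}-m^{-s}\bigr).\]
Expanding in powers of \(1/m\) gives an expansion as in Remark \ref{rem:shift}, in the variable \(s+1\), with leading term \(sZ_1(s+1;-1/\alpha,\beta/\alpha)\). The number \(-1/\alpha\) has type \(\gamma\), and \((-1/\alpha,\beta/\alpha)\) is quadratic exactly when \((\alpha,\beta)\) is.
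\end{proof}

Now let \(r\) be even, and let \(\omega\in C_c^\infty(-\frac12,\frac12)\) have integral \(1\). The formula
\[ f(x,y)=\omega(x)B_r(\{y-\alpha x\}),\qquad |x|\le\tfrac12,\]
defines a function of class \(C^{r-2}\) on \(\T^2=\R^2/\Z^2\). Let \(f_0(x)=f(x,\alpha x)\) be its restriction to an orbit of the Kronecker flow, and let \(H=-d^2/dx^2+x^2\) on \(L^2(\R)\).

\begin{corollary}
The zeta function \(\trace(f_0H^{-s})\) extends meromorphically to \(\C\) if \(\alpha\) is quadratic. Otherwise it has the natural boundary \(\re(s)=1-r/(2\gamma)\).
\end{corollary}

\begin{proof}
We have \(f_0(x)=\sum_{n\in\Z}B_r(\{n\alpha\})\omega(x-n)\), and the coefficients are even in \(n\). As in \cite{BES}, Mehler's formula gives, for \(\re(s)>1\),
\[ \Gamma(s)\,\trace(f_0H^{-s})=\int_0^\infty\frac{t^{s-1}}{\sqrt{2\pi\sinh2t}}\int_\R f_0(x)e^{-x^2\tanh t}\,dx\,dt.\]
The term \(n=0\) has compact support, so Taylor expansion at \(t=0\) shows that its contribution is meromorphic on \(\C\). Remove it, and call the remaining function \(f_1\). Then \(Q(\tau)=\int f_1(x)e^{-\tau x^2}dx\) is \(O(\tau^{-1/2})\) at \(0\), decays exponentially at infinity, and
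\[ Y(s):=\int_0^\infty\tau^{s-3/2}Q(\tau)\,d\tau=\Gamma(s-\tfrac12)\int_\R f_1(x)|x|^{1-2s}dx.\]
Expanding \(|n+x|^{1-2s}\) in powers of \(x/n\) gives an expansion of \(Y\) as in Remark \ref{rem:shift}, in the variable \(2s-1\), with leading term \(2\Gamma(s-\frac12)Z_r(2s-1;\alpha,0)\).

With \(\tau=\tanh t\) we have
\[ \frac{t^{s-1}dt}{\sqrt{2\pi\sinh2t}}=\frac{\tau^{s-3/2}}{2\sqrt\pi}\Bigl(\frac{\operatorname{artanh}\tau}{\tau}\Bigr)^{s-1}\frac{d\tau}{\sqrt{1-\tau^2}}.\]
The range \(\tau\ge\frac12\) contributes an entire function. On the remaining range we expand in powers of \(\tau^2\). This expands \(\Gamma(s)\trace(f_1H^{-s})\) in the functions \(Y(s+2l)\), with leading term \(Y(s)/(2\sqrt\pi)\). Remark \ref{rem:shift} now applies.
\end{proof}

We turn to the proof of Theorem \ref{thm:main}. We may assume that \(0<\alpha<1\). Write \(e(x)=e^{2\pi ix}\) and \(\hat w(y)=\int w(\eta)e(-y\eta)\,d\eta\). We normalize the observable as
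\[ B(x):=-\frac{B_r(\{x\})}{r!}\sim\sum_{k\ne0}\kappa(k)e(kx),\qquad\kappa(x):=(2\pi ix)^{-r}.\]
In place of the Gaussian weight of \cite{BES} we allow any smooth weight with compact support in \((0,\infty)\). This freedom is needed in Section \ref{sec:grids}.

\begin{definition}
For \(w\in C_c^\infty(0,\infty)\), the \emph{normalized ergodic average} is
\[ F(t)=F_w(t):=e^{(r-1)t}\sum_{n}B(n\alpha+\beta)\,w(ne^{-t}),\qquad t\in\R.\]
\end{definition}

The function \(F\) is smooth and vanishes for all sufficiently negative \(t\). Termwise integration gives, for \(\re(z)>r\),
\begin{equation}\label{eq:mellin}
G(z):=\int_\R F(t)e^{-zt}dt=-\frac{\tilde w(s)}{r!}\,Z_r(s),\qquad s=z+1-r,
\end{equation}
where \(\tilde w(s)=\int w(\eta)\eta^{s-1}d\eta\) is entire. The line in Theorem \ref{thm:main} corresponds to
\[ \re(z)=\rho:=r(1-1/\gamma).\]
Constants below may depend on \(\alpha,\beta,r\) and \(w\).

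We separate the low and high frequencies of \(B\), as in Ewald summation. Fix \(\phi\in C_c^\infty(-\frac12,\frac12)\) with \(0\le\phi\le1\) and \(\phi=1\) near \(0\). Define \(b\) by
\[ \hat b=(1-\phi)\kappa.\]
The \(r\)th derivative of \(b\) is the Dirac mass at \(0\) minus a Schwartz function. High derivatives of \(x^l\hat b(x)\) are integrable for each \(l\ge0\). Hence \(b\) is bounded and smooth up to \(0\) from either side, and all its derivatives decrease rapidly at infinity. It is continuous if \(r\ge2\). If \(r=1\) it jumps by \(1\) at \(0\), and we take it to be right-continuous.

\begin{lemma}
Let \(N=e^t\). For every \(K>0\),
\begin{multline}\label{eq:split}
F(t)=\Bigl(\frac NK\Bigr)^{r-1}\sum_{n,m\in\Z}b\bigl(K(n\alpha+\beta+m)\bigr)\,w(n/N)\\
+\sum_{k\ne0}\sum_{m\in\Z}e(k\beta)\,\phi(k/K)\,\kappa(k/N)\,\hat w\bigl(N(m-k\alpha)\bigr).
\end{multline}
\end{lemma}

\begin{proof}
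We have
\[ B(x)=K^{1-r}\sum_mb\bigl(K(x+m)\bigr)+\sum_{k\ne0}\phi(k/K)\kappa(k)e(kx),\]
because both sides are right-continuous and have the same Fourier coefficients. Substitute this into the definition of \(F\). Poisson summation gives \(\sum_ne(kn\alpha)w(n/N)=N\sum_m\hat w(N(m-k\alpha))\), and \(N^r\kappa(k)=\kappa(k/N)\).
\end{proof}

\begin{remark}
The decay of \(\hat w\) in \eqref{eq:split} is a quantitative form of the repeated solution of the cohomological equation in \cite{BES}. Solving \(u(x+\alpha)-u(x)=e(kx)\) and summing by parts gains a factor \(N^{-1}\) and loses one small divisor. The high frequencies are too large to be treated in this way, and form the first sum.
\end{remark}

Put \(\delta_j=p_j-q_j\alpha\), where \(p_0=0\) and \(q_0=1\). We use the standard facts \cite{Khinchin}
\begin{equation}\label{eq:cf}
\frac1{2q_{j+1}}<|\delta_j|<\frac1{q_{j+1}},\qquad q_{j+2}\ge2q_j,\qquad |m-k\alpha|\ge|\delta_j|\ \text{ if }0<|k|<q_{j+1}.
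\end{equation}
Set
\[ t_j:=-\log|\delta_j|,\qquad A_j:=e^{t_j}/q_j.\]
Then \(A_j\) is comparable to \(q_{j+1}/q_j\), so it is bounded exactly when the partial quotients of \(\alpha\) are bounded. For \(t\ge0\) define
\begin{equation}\label{eq:mu}
\mu(t):=r\max_{j\ge0}\bigl(\min(t,t_j)-\log q_j\bigr).
\end{equation}
This function is continuous and nonnegative. The \(j\)th term in the maximum is bounded in \(t\), and is at most \(t(1-t_j^{-1}\log q_j)\), with equality at \(t=t_j\). Therefore
\begin{equation}\label{eq:growth}
\limsup_{t\to\infty}\mu(t)/t=\rho.
\end{equation}

\begin{lemma}\label{lem:bounds}
The following estimates hold uniformly in \(j\) and \(N=e^t\).
\begin{itemize}
\item[a)] If \(K=q_j\), the first term in \eqref{eq:split} is \(O\bigl((N/K)^{r-1}(1+N/K)\bigr)\).
\item[b)] For any \(K\), the terms with \(0<|k|<q_j\) in the second sum contribute \(O\bigl((q_j/N)\max_{l<j}A_l^r\bigr)\).
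\item[c)] \(|F(t)|\le Ce^{\mu(t)}\) for \(t\ge0\).
\end{itemize}
\end{lemma}

\begin{proof}
For a), cover the range of \(n\) by \(O(1+N/K)\) blocks of \(K\) consecutive integers. When \(n\) runs over a block and \(m\) over \(\Z\), the numbers \(K(n\alpha+\beta+m)\) are \(\frac12\)-separated, by \eqref{eq:cf}. So each block contributes \(O(1)\) to the sum.

For b), let \(l<j\). The numbers \(m-k\alpha\) with \(q_l\le k<q_{l+1}\), together with \(0\), are \(|\delta_l|\)-separated. Since \(|\hat w(y)|\le C|y|^{-r-1}\), these terms contribute at most
\[ C(N/q_l)^r(N|\delta_l|)^{-r-1}\le2CA_l^r\,q_{l+1}/N.\]
The same holds for negative \(k\), and \(\sum_{l<j}q_{l+1}\le4q_j\).

For c), choose \(j\) with \(q_j\le N<q_{j+1}\) and take \(K=q_j\). Only \(|k|<q_j\) occurs in the second sum. As \(t<t_j\), we have \((N/q_j)^r\le e^{\mu(t)}\). For \(l<j\) we have \(t_l\le t+\log2\), so \(A_l^r\le2^re^{\mu(t)}\). Now apply a) and b).
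\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} a)]
By Lemma \ref{lem:bounds} c) and \eqref{eq:growth}, \(G\) is holomorphic for \(\re(z)>\rho\). So \eqref{eq:mellin} continues \(Z_r\) meromorphically to the required half-plane. There are no poles, because at any given \(s\) we can choose \(w\) with \(\tilde w(s)\ne0\).
\end{proof}

\section{Spectral gaps from analytic continuation}

Suppose that the line in Theorem \ref{thm:main} is not a natural boundary. Poles are isolated, so \(Z_r\) continues holomorphically across some point of the line. By \eqref{eq:mellin} there is then \(\tau_0\in\R\) such that
\begin{equation}\label{eq:hyp}
\text{for every \(w\), \(G\) continues holomorphically to a neighbourhood of \(\rho+i\tau_0\).}
\end{equation}
We translate this into a property of \(F\) by Gaussian summation. For \(h>0\), define the entire function
\[ G_h(z):=\int_\R F(t)e^{-zt-ht^2}dt.\]

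\begin{lemma}\label{lem:gauss}
Assume \eqref{eq:hyp} and fix \(w\). There are \(d>0\) and \(C\) such that \(|G_h(z)|\le C\) whenever \(h>0\), \(|\re(z)-\rho|\le d\) and \(|\im(z)-\tau_0|\le d\).
\end{lemma}

\begin{proof}
Choose \(d\) so that \(G\) is holomorphic near the closed disc of radius \(6d\) about \(\rho+i\tau_0\). For any real \(c\),
\[ e^{-zt-ht^2}=\frac1{i\sqrt{4\pi h}}\int_{\re(\zeta)=c}e^{(\zeta-z)^2/4h}e^{-\zeta t}\,d\zeta.\]
By Fubini's theorem,
\[ G_h(z)=\frac1{i\sqrt{4\pi h}}\int_{\re(\zeta)=\rho+d}G(\zeta)\,e^{(\zeta-z)^2/4h}\,d\zeta.\]
Let \(d'=\rho+d-\re(z)\in[0,2d]\), and write \(y=\im(\zeta-z)\). Replace the part \(|y|\le2d'\) of the contour by the two segments joining its endpoints to \(z\). The triangle swept out lies in the disc. On the new contour \(G\) is bounded independently of \(z\), and \(|\re(\zeta-z)|\le|y|/2\). Hence
\[ |G_h(z)|\le Ch^{-1/2}\int_\R e^{-3y^2/16h}dy,\]
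and the right side does not depend on \(h\).
\end{proof}

\begin{definition}
For a nonempty open interval \(I\), let \(\mathcal S_I\) be the space of functions
\[ \psi(u)=\int\check\psi(\tau)e^{-i\tau u}d\tau,\qquad\check\psi\in C_c^\infty(I).\]
A function \(E\in L^\infty(\R)\) has a \emph{spectral gap on \(I\)} if \(\int E\psi=0\) for all \(\psi\in\mathcal S_I\).
\end{definition}

In the situation of Lemma \ref{lem:gauss} we take \(I=(\tau_0-d,\tau_0+d)\). For \(\psi\in\mathcal S_I\) and \(|\epsilon-\rho|\le d\) we have
\begin{equation}\label{eq:pairing}
\int_\R F(t)e^{-\epsilon t-ht^2}\psi(t-T)\,dt=\int_I\check\psi(\tau)e^{i\tau T}G_h(\epsilon+i\tau)\,d\tau.
\end{equation}
This is bounded uniformly in \(h>0\) and \(T\in\R\).

\begin{corollary}\label{cor:limits}
Assume \eqref{eq:hyp}, and suppose that \(\alpha\) has bounded partial quotients. If \(T_n\to\infty\) and \(F(T_n+u)\to E(u)\) for every \(u\), then \(E\) has a spectral gap on \(I\).
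\end{corollary}

\begin{proof}
Here \(\rho=0\), and \(F\) is bounded by Lemma \ref{lem:bounds} c). Take \(\epsilon=0\) in \eqref{eq:pairing}. Let \(h\to0\) along a sequence for which \(\tau\mapsto G_h(i\tau)\) converges weak-\(*\) in \(L^\infty(I)\). The Riemann--Lebesgue lemma then shows that \(\int F(T+u)\psi(u)\,du\to0\) as \(T\to\infty\). The result follows by dominated convergence.
\end{proof}

The next lemma is a classical form of the uncertainty principle.

\begin{lemma}\label{lem:unique}
Let \(E\) be bounded and continuous, with a spectral gap on some interval \(I\). If \(E(u)=O(e^{-|u|})\) on one of the two half-lines, then \(E=0\).
\end{lemma}

\begin{proof}
Choose a nonzero \(\psi\in\mathcal S_I\). For small real \(\tau\), the function \(\psi(u)e^{-i\tau u}\) also lies in \(\mathcal S_I\). So
\[ z\longmapsto\int_\R E(u)\psi(u)e^{-zu}du\]
vanishes on a segment of the imaginary axis. This function is continuous on a closed vertical strip having the axis as one edge, and is holomorphic inside. By Schwarz reflection it vanishes identically, so \(E\psi=0\). The zeros of the real analytic function \(\psi\) are isolated, so \(E=0\).
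\end{proof}

\section{Large partial quotients}

When \(A_j\) is large, \(F\) has a peak of height about \(A_j^r\) near \(t_j\). We first compute its shape.

\begin{lemma}\label{lem:profile}
Let \(j\to\infty\) along a sequence such that \(A_j\to\infty\) and \(A_l\le A_j\) for all \(l<j\). Suppose also that \(q_j\beta\to\theta\) mod \(\Z\), and that \(\delta_j\) has constant sign \(\sigma\). Then, for every \(u\in\R\),
\[ A_j^{-r}F(t_j+u)\longrightarrow P(u):=e^{ru}\sum_{n\ne0}\kappa(n)e(n\theta)\,\hat w(\sigma ne^u).\]
The function \(P\) is continuous, and \(P(u)=O(e^{-u})\) as \(u\to+\infty\). If \(w\ge0\) and \(w\ne0\), then \(P\ne0\).
\end{lemma}

\begin{proof}
Fix \(u\), and use \eqref{eq:split} with \(N=e^u/|\delta_j|=e^uA_jq_j\) and \(K=q_{j+1}\). By Lemma \ref{lem:bounds}, the first term is \(O(1)\), and the terms with \(|k|<q_j\) contribute \(O(A_j^{r-1})\).

The remaining terms have \(q_j\le|k|<q_{j+1}/2\), so \(\kappa(k/N)=O(A_j^r)\). By \eqref{eq:cf}, the corresponding numbers \(y=N(m-k\alpha)\) are \(e^u\)-separated. If \((k,m)\) is not an integer multiple of \((q_j,p_j)\), then
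\[ q_j|m-k\alpha|=|mq_j-kp_j+k\delta_j|\ge\tfrac12,\]
so \(|y|\ge e^uA_j/2\). These terms therefore contribute \(o(A_j^r)\). The multiples \((k,m)=n(q_j,p_j)\) contribute
\[ A_j^re^{ru}\sum_{n\ne0}\phi(nq_j/q_{j+1})\,\kappa(n)\,e(nq_j\beta)\,\hat w(\sigma ne^u).\]
Dominated convergence gives the limit. Continuity and decay of \(P\) follow from the rapid decay of \(\hat w\).

Finally, the Fourier expansion of \(B\) gives
\[ P(u)=e^{ru}\int_0^\infty B(\theta-\sigma e^u\eta)\,w(\eta)\,d\eta.\]
On a small open interval on either side of \(\theta\), the function \(B\) is a polynomial without zeros. So if \(w\ge0\) and \(w\ne0\), then \(P(u)\ne0\) for all sufficiently negative \(u\).
\end{proof}

We next choose damping factors for which a single peak dominates, in the manner of P\'olya peaks.

\begin{lemma}\label{lem:peaks}
Suppose that \((A_j)\) is unbounded, and let \(d>0\). There are \(\epsilon\ge0\) with \(|\epsilon-\rho|\le d\), and a sequence of pairs \((h,j)\) with \(h>0\) and \(h\to0\), such that \(W(t)=\epsilon t+ht^2\) satisfies the following.
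\begin{itemize}
\item[a)] The maximum \(M\) of \(\mu-W\) on \([0,\infty)\) is attained at \(t_j\), and \(M\to\infty\).
\item[b)] \(\mu(t_j)=r\log A_j\) and \(0\le W'(t_j)\le r\).
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that \(\rho<r\). If \(\rho=0\), take \(\epsilon=0\). Otherwise take \(0<\epsilon<\rho\) with \(\rho-\epsilon<\min(d,r-\rho)\). In both cases \(\mu(t)-\epsilon t\) is unbounded above. So as \(h\to0\), the maximum \(M\) and any point \(T\) at which it is attained tend to infinity. From \(W(T)\le\mu(T)\) and \eqref{eq:growth} we get \(hT\le\rho-\epsilon+o(1)\). Thus, for small \(h\),
\[ 0<W'(T)\le2\rho-\epsilon+o(1)<r.\]
Let \(j\) attain the maximum in \eqref{eq:mu} at \(T\). Then \(T\) also maximizes \(r\min(t,t_j)-W(t)\). If \(T\ne t_j\), this function has derivative \(r-W'(T)\) or \(-W'(T)\) at \(T\), and neither is zero. Hence \(T=t_j\), and a) and b) follow.

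Now suppose that \(\rho=r\), so that \(\log q_j=o(t_j)\) along a subsequence. Take \(\max(0,r-d)<\epsilon<r\) and \(h=(r-\epsilon)/(2t_j)\). Then \(W'(t_j)=r\). For \(l\ge j\),
\[ r\bigl(\min(t,t_l)-\log q_l\bigr)-W(t)\le rt-W(t)-r\log q_j\le\tfrac12(r-\epsilon)t_j-r\log q_j,\]
with equality for \(l=j\) and \(t=t_j\). For \(l<j\) the left side is at most \(r\log(2q_j)=o(t_j)\). This gives a) and b) for large \(j\) in the subsequence.
\end{proof}

\begin{proposition}\label{prop:unbounded}
If \(\alpha\) has unbounded partial quotients, then \(\re(s)=1-r/\gamma\) is a natural boundary for \(Z_r\).
\end{proposition}

\begin{proof}
Otherwise \eqref{eq:hyp} holds. Fix a nonzero \(w\ge0\), take \(d\) from Lemma \ref{lem:gauss}, and apply Lemma \ref{lem:peaks}. Since \(r\log A_j=\mu(t_j)\ge M\), we have \(A_j\to\infty\). Since \(\mu(t_j)\ge r\log A_l\) for \(l<j\), we also have \(A_l\le A_j\). Pass to a subsequence along which Lemma \ref{lem:profile} applies and \(W'(t_j)\to c\ge0\). Consider
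\[ E_j(u):=e^{-M}F(t_j+u)e^{-W(t_j+u)}=A_j^{-r}F(t_j+u)\,e^{-W'(t_j)u-hu^2}.\]
These functions are uniformly bounded. For \(t_j+u\ge0\) this follows from Lemma \ref{lem:bounds} c), and on the negative half-line \(F\) is bounded and has bounded support. They converge pointwise to \(E(u)=P(u)e^{-cu}\).

By \eqref{eq:pairing}, \(\int E_j\psi=O(e^{-M})\) for every \(\psi\in\mathcal S_I\). So \(E\) is bounded and has a spectral gap on \(I\). But \(E\) is continuous, nonzero and \(O(e^{-u})\) as \(u\to+\infty\). This contradicts Lemma \ref{lem:unique}.
\end{proof}

\section{Asymptotic orbits of the diagonal flow}\label{sec:grids}

In this section \(\alpha\) has bounded partial quotients. Thus \(\gamma=1\), and there is \(c_0>0\) such that \(|k|\,|m-k\alpha|\ge c_0\) for all integers \(m\) and \(k\ne0\).

A \emph{grid} is a translate \(L\) of a lattice of covolume \(1\) in \(\R^2\). We write its points as \(p=(\xi,\eta)\). Let \(L^*\) be the dual of the lattice \(L-L\), with points \(v=(x,y)\). It is the image of \(L-L\) under rotation by a right angle. The character
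\[ \chi_L(v):=e(v\cdot p),\qquad v\in L^*,\]
does not depend on the choice of \(p\in L\).

Grids form a homogeneous space for \(\mathrm{SL}_2(\R)\ltimes\R^2\). A sequence converges to \(L\) exactly when it has the form \(R_nL\) with \(R_n\to1\) in this group. By Mahler's criterion, a family of grids is relatively compact if the nonzero vectors of the dual lattices are bounded away from \(0\).

We use the maps
\begin{gather*}
g_t(\xi,\eta)=(e^t\xi,e^{-t}\eta),\\
U_{a,a'}(\xi,\eta)=(\xi+a\eta+a',\eta),\qquad S_{c,c'}(\xi,\eta)=(\xi,\eta+c\xi+c').
\end{gather*}
They satisfy
\begin{equation}\label{eq:conj}
g_tU_{a,a'}g_{-t}=U_{e^{2t}a,\,e^ta'},\qquad g_tS_{c,c'}g_{-t}=S_{e^{-2t}c,\,e^{-t}c'}.
\end{equation}
Applying \(U_{a,a'}\) to a grid sends the dual vector \((x,y)\) to \((x,y-ax)\), and multiplies the value of the character by \(e(a'x)\). Applying \(S_{c,c'}\) sends \((x,y)\) to \((x-cy,y)\), and multiplies the value by \(e(c'y)\).

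The orbit of the rotation determines the grids
\[ L_0:=\{(n\alpha+\beta+m,\;n):n,m\in\Z\},\qquad L_t:=g_tL_0.\]
The lattice \(L_t^*\) consists of the vectors \((ke^{-t},(m-k\alpha)e^t)\), on which the character takes the values \(e(k\beta)\). So \eqref{eq:split}, with \(K=N\), says that \(F_w(t)=\Phi_w(L_t)\), where
\begin{equation}\label{eq:Phi}
\Phi_w(L):=\sum_{(\xi,\eta)\in L}b(\xi)w(\eta)+\sum_{v=(x,y)\in L^*,\ x\ne0}\chi_L(v)\,\phi(x)\kappa(x)\,\hat w(y).
\end{equation}

A nonzero vector of \(L_t^*\) satisfies either \(|xy|\ge c_0\), or \(x=0\) and \(|y|\ge e^t\). Hence \(\{L_t:t\ge0\}\) is relatively compact. Let \(\Omega\) be its set of limit points as \(t\to\infty\). This set is compact and invariant under every \(g_t\), and
\begin{equation}\label{eq:admissible}
|xy|\ge c_0\qquad\text{for all }L\in\Omega\text{ and all nonzero }(x,y)\in L^*.
\end{equation}
In particular, for \(L\in\Omega\), each coordinate function is injective on \(L^*\) and on \(L\).

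Where \(|xy|\ge c_0\) we have \(|\kappa(x)|\le C|y|^r\). So the terms of both sums in \eqref{eq:Phi} decrease rapidly in \(|p|\) and \(|v|\), uniformly for \(L\) in \(\Omega\cup\{L_t:t\ge0\}\).

\begin{lemma}\label{lem:hull}
Let \(L\in\Omega\). There are \(T_n\to\infty\), \(\epsilon_L\in\{0,1\}\) and \(\eta_L\in\R\) such that, for all \(w\) and \(u\),
\[ F_w(T_n+u)\longrightarrow E_{L,w}(u):=\Phi_w(g_uL)-\epsilon_L\,w(e^{-u}\eta_L).\]
The function \(E_{L,w}\) is bounded and continuous.
\end{lemma}

\begin{proof}
Write \(L_{T_n}=R_nL\) with \(T_n\to\infty\) and \(R_n\to1\). We pass to the limit term by term in \(\Phi_w(g_uR_nL)\), using dominated convergence. By \eqref{eq:admissible}, the terms of the second sum converge to those of \(\Phi_w(g_uL)\). So do the terms of the first sum, unless \(r=1\) and \(L\) has a point \((0,\eta_L)\) at the jump of \(b\).

There is at most one such point. After passing to a subsequence, the first coordinate of \(R_n(0,\eta_L)\) is either always nonnegative or always negative. These cases give \(\epsilon_L=0\) and \(\epsilon_L=1\) respectively. Finally, each term of \(\Phi_w(g_uL)\) is continuous in \(u\), and the same domination gives continuity and boundedness of the sum.
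\end{proof}

The arithmetic of \((\alpha,\beta)\) enters through the next lemma.

\begin{lemma}\label{lem:pair}
If \((\alpha,\beta)\) is not quadratic, then there are \(L,L'\in\Omega\) and \((a,a')\ne(0,0)\) with \(L'=U_{a,a'}L\).
\end{lemma}

\begin{proof}
By compactness there are \(T_n\to\infty\) and \(T_n'\) with \(T_n'-T_n\to\infty\), such that \(L_{T_n'}=R_nL_{T_n}\) and \(R_n\to1\). The products \(g_tS_{c,c'}U_{a,a'}\) give coordinates near the identity of \(\mathrm{SL}_2(\R)\ltimes\R^2\). After changing \(T_n'\) by \(o(1)\) we therefore have
\[ L_{T_n'}=S_nU_nL_{T_n},\]
where \(S_n=S_{c_n,c_n'}\) and \(U_n=U_{a_n,a_n'}\) tend to the identity.

Suppose that \(U_n=1\) for some large \(n\). Put \(\Lambda=\Z+\alpha\Z\) and \(\lambda=e^{T_n'-T_n}>1\). The map \(S_n\) preserves first coordinates, and those of \(L_t\) form the set \(e^t(\beta+\Lambda)\). Hence \(\lambda(\beta+\Lambda)=\beta+\Lambda\), which means that
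\begin{equation}\label{eq:unit}
\lambda\Lambda=\Lambda,\qquad(\lambda-1)\beta\in\Lambda.
\end{equation}
The first relation shows that \(\lambda\in\Lambda\setminus\Z\). Then \(\lambda\alpha\in\Lambda\) is a quadratic equation for \(\alpha\). The second relation gives \(\beta\in\Q(\alpha)\). This contradicts the hypothesis.

So \(U_n\ne1\) for all large \(n\), and we can choose \(u_n\ge0\) with
\[ \max\bigl(e^{2u_n}|a_n|,\;e^{u_n}|a_n'|\bigr)=1.\]
Pass to a subsequence along which \((e^{2u_n}a_n,e^{u_n}a_n')\to(a,a')\) and \(L_{T_n+u_n}\to L\). By \eqref{eq:conj}, \(g_{u_n}S_ng_{-u_n}\to1\), and so \(L_{T_n'+u_n}\to U_{a,a'}L\).
\end{proof}

\begin{lemma}\label{lem:decay}
If \(L\) and \(L'=U_{a,a'}L\) lie in \(\Omega\), then \(E_{L',w}(u)-E_{L,w}(u)=O(e^u)\) as \(u\to-\infty\).
\end{lemma}

\begin{proof}
The terms involving \(\epsilon_L\) and \(\epsilon_{L'}\) vanish for sufficiently negative \(u\). The first sums in \eqref{eq:Phi} differ by
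\[ \sum_{(\xi,\eta)\in L}\Bigl(b\bigl(e^u(\xi+a\eta+a')\bigr)-b(e^u\xi)\Bigr)\,w(e^{-u}\eta).\]
Only points with \(0<\eta\le Ce^u\) contribute. Since \(L\) is discrete, all these points satisfy \(|\xi|>|a|+|a'|\) once \(u\) is sufficiently negative. The two arguments of \(b\) then lie on the same side of \(0\), and differ by \(O(e^u)\). By the mean value theorem, the sum is bounded by
\[ Ce^u\sum_{p\in g_uL}(1+|p|)^{-3}.\]
This is \(O(e^u)\), because \(\Omega\) is compact.

By \eqref{eq:conj}, the second sums differ by
\[ \sum_{0\ne v\in(g_uL)^*}\chi_{g_uL}(v)\,\phi(x)\kappa(x)\Bigl(e(e^ua'x)\,\hat w(y-e^{2u}ax)-\hat w(y)\Bigr).\]
Here \(|x|\le\frac12\) and \(|\kappa(x)|\le C|y|^r\), and the bracket is \(O(e^u(1+|y|)^{-r-3})\). So this sum is also \(O(e^u)\).
\end{proof}

It remains to tell the two limit functions apart. We do this by reading off the dual lattice from the functionals \(\Phi_w\), using oscillating weights. The computation is the usual one for the diffraction amplitudes of a cut-and-project set (compare \cite{Hof}).

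\begin{lemma}\label{lem:diffraction}
Let \(L\in\Omega\) and \(y_0\ne0\). Fix a nonnegative \(w\in C_c^\infty(0,\infty)\) of integral \(1\), and put
\[ w_T(\eta)=T^{-1}w(\eta/T)\,e(y_0\eta).\]
If \(L^*\) contains a vector \(v_0=(x_0,y_0)\), then \(\Phi_{w_T}(L)\to\chi_L(v_0)\kappa(x_0)\) as \(T\to\infty\). Otherwise \(\Phi_{w_T}(L)\to0\).
\end{lemma}

\begin{proof}
There is at most one such \(v_0\). If there is none, expressions containing it are to be read as \(0\). We have \(\hat w_T(y)=\hat w(T(y-y_0))\). By dominated convergence, the second sum in \eqref{eq:Phi} tends to \(\chi_L(v_0)\phi(x_0)\kappa(x_0)\).

For a Schwartz function \(b_1\), Poisson summation gives
\[ \sum_{(\xi,\eta)\in L}b_1(\xi)w_T(\eta)=\sum_{v\in L^*}\chi_L(v)\,\hat b_1(x)\,\hat w(T(y-y_0))\longrightarrow\chi_L(v_0)\hat b_1(x_0).\]
Only the zero vector of \(L^*\) has \(y=0\). So the same computation with \(y_0=0\) shows that \(\sum_Lb_2(\xi)|w_T(\eta)|\to\int b_2\) for every Schwartz function \(b_2\).

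By cutting off \(b\) near \(0\), we can find Schwartz functions \(b_1,b_2\) with \(|b-b_1|\le b_2\) and \(\int b_2\) as small as we please. Hence the first sum in \eqref{eq:Phi} tends to \(\chi_L(v_0)\hat b(x_0)\). Since \(\hat b+\phi\kappa=\kappa\), the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} c)]
By Proposition \ref{prop:unbounded} we may assume that \(\alpha\) has bounded partial quotients. Suppose that \eqref{eq:hyp} holds, and take \(L\) and \(L'=U_{a,a'}L\) from Lemma \ref{lem:pair}.

For each \(w\), the functions \(E_{L,w}\) and \(E_{L',w}\) have a common spectral gap, by Corollary \ref{cor:limits} and Lemma \ref{lem:hull}. By Lemmas \ref{lem:decay} and \ref{lem:unique}, they are equal. Evaluating at \(u=0\) gives
\[ |\Phi_w(L')-\Phi_w(L)|\le2\sup|w|\qquad\text{for all }w\in C_c^\infty(0,\infty).\]
Since \(\sup|w_T|\to0\), the limits in Lemma \ref{lem:diffraction} are the same for \(L\) and \(L'\), for every \(y_0\ne0\).

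Let \(v=(x,y)\) be a nonzero vector of \(L^*\). Then \((x,y-ax)\in(L')^*\), and \(y-ax\ne0\) by \eqref{eq:admissible}. Take \(y_0=y-ax\). It follows that \(L^*\) contains a vector \((x_0,y-ax)\) with \(|\kappa(x_0)|=|\kappa(x)|\), that is, with \(x_0=\pm x\). The first coordinate is injective on \(L^*\), so this vector is \(\pm v\). Therefore \(ax=0\) or \(ax=2y\). If \(a\ne0\), the whole lattice \(L^*\) lies on the line \(ax=2y\), which is impossible.

Thus \(a=0\) and \((L')^*=L^*\). Equality of the limits now says that \(\chi_{L'}=\chi_L\), so \(e(a'x)=1\) for all \((x,y)\in L^*\). The first coordinates of \(L^*\) form a subgroup of \(\R\) of rank two, which is dense. Hence \(a'=0\). This contradicts \((a,a')\ne(0,0)\).
\end{proof}

In the quadratic case the orbit \(L_t\) approaches a periodic orbit, and this produces the poles found by Hecke.

\begin{proof}[Proof of Theorem \ref{thm:main} b)]
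Let \((\alpha,\beta)\) be quadratic. Then \(\alpha\) has bounded partial quotients. The multipliers of \(\Lambda=\Z+\alpha\Z\) form an order in \(\Q(\alpha)\), and this order has a unit greater than \(1\) of norm \(1\). Choose an integer \(n\ge1\) with \(n\beta\in\Lambda\). Some positive power \(\lambda\) of the unit acts trivially on the finite group \(n^{-1}\Lambda/\Lambda\), and so satisfies \eqref{eq:unit}.

Write \(\xi\mapsto\bar\xi\) for Galois conjugation, and put
\[ L_\circ=\Bigl\{\Bigl(\xi,\frac{\bar\xi}{\bar\alpha-\alpha}\Bigr):\xi\in\beta+\Lambda\Bigr\},\qquad c=\frac1{\alpha-\bar\alpha},\qquad c'=\frac{\bar\beta-\beta}{\alpha-\bar\alpha}.\]
Then \(L_0=S_{c,c'}L_\circ\). Since \(\bar\lambda=\lambda^{-1}\), the grid \(L=g_tL_\circ\) depends periodically on \(t\), with period \(\log\lambda\). By \eqref{eq:conj},
\[ L_t=S_{c\epsilon^2,\,c'\epsilon}\,L,\qquad\epsilon=e^{-t}.\]
In particular \(L\in\Omega\). Formula \eqref{eq:Phi} becomes
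\[ F(t)=\sum_{L}b(\xi)\,w(\eta+c\epsilon^2\xi+c'\epsilon)+\sum_{L^*}\chi_L(v)\,e(c'\epsilon y)\,(\phi\kappa)(x-c\epsilon^2y)\,\hat w(y),\]
where the terms with \(x=c\epsilon^2y\) are omitted.

Fix \(J\ge1\). We expand in \(\epsilon\) to order \(J\), holding \(L\) fixed. In the first sum, all derivatives in \(\epsilon\) decrease rapidly in \((\xi,\eta)\), uniformly for \(0\le\epsilon\le1\). So Taylor's formula applies term by term.

In the second sum, the terms with \(|y|>\epsilon^{-1/2}\) contribute \(O(\epsilon^J)\), by the uniform decay of the terms of \(\Phi_w(L_t)\). For the other terms, \eqref{eq:admissible} gives \(|c\epsilon^2y|\le|x|/2\) when \(\epsilon\) is small. On \([0,\epsilon]\) their derivatives of order at most \(J\) vanish unless \(|x|\le1\), and are bounded by a fixed polynomial in \(|y|\) times \(|\hat w(y)|\). So Taylor's formula applies to these terms too. The sums of the Taylor coefficients may then be extended over all nonzero \(v\in L^*\), at a cost of \(O(\epsilon^J)\).

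The resulting coefficients depend on \(t\) only through \(L\). Hence
\[ F(t)=\sum_{0\le l<J}e^{-lt}P_l(t)+O(e^{-Jt}),\qquad t\ge0,\]
where the \(P_l\) are continuous and have period \(\log\lambda\). Since
\[ \int_0^\infty P_l(t)e^{-(z+l)t}dt=\frac1{1-\lambda^{-(z+l)}}\int_0^{\log\lambda}P_l(t)e^{-(z+l)t}dt,\]
the function \(G\) is meromorphic for \(\re(z)>-J\), with at most simple poles. As \(J\) and \(w\) are arbitrary, \eqref{eq:mellin} shows that \(Z_r\) is meromorphic on \(\C\). Its poles are simple and lie among the points
\[ s=1-r-l+\frac{2\pi ik}{\log\lambda},\qquad l=0,1,2,\ldots,\quad k\in\Z.\qedhere\]
\end{proof}

\end{document}
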